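\documentclass[11pt, a4paper]{amsproc}

\usepackage{amsmath,amssymb,amsthm,url}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cj}{\mathcal{C}}
\newcommand{\HK}{\mathrm{HK}}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{plain}

\title{An inverse theorem for Gowers norms on all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This note proves an inverse theorem for the Gowers norms of every order on arbitrary finite groups. We show that, up to an error of small $U^k$-norm, a bounded function on a finite group lives on a quotient having a nilpotent subgroup of bounded index, with class bounded in terms of $k$ alone. We deduce that a function of large $U^k$-norm correlates with a nilspace polynomial of bounded degree and complexity on a coset of a subgroup of bounded index. In contrast to the abelian case, degree $k-1$ does not suffice when $k\geq 4$. The same method shows that probabilistically nilpotent finite groups have nilpotent subgroups of bounded index and class.
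\end{abstract}

\maketitle

\section*{Introduction and basic definitions}

Higher-order Fourier analysis, which began with the work of Gowers \cite{Gowers}, explains the non-uniformity of functions by polynomial maps. Let $G$ be a finite group and let $f\colon G\to\C$. For $h\in G$ we put $(\Delta_hf)(x):=f(hx)\overline{f(x)}$, and we define the \emph{Gowers norms} by
\begin{equation}\label{eq:gowers}
\|f\|_{U^1}:=|\E_x f(x)|,\qquad \|f\|_{U^{k+1}}^{2^{k+1}}:=\E_h\|\Delta_hf\|_{U^k}^{2^k}.
\end{equation}
All averages, inner products and $L^2$-norms refer to uniform probability measures. We call $f$ \emph{$1$-bounded} if $|f|\leq1$. Such a function satisfies $\|f\|_{U^k}=1$ exactly when it is a polynomial map to the circle of degree at most $k-1$ in the sense of Leibman \cite{Leibman}. The \emph{inverse problem} asks for the structure of the $1$-bounded functions with $\|f\|_{U^k}\geq\delta$, where $\delta>0$ is fixed and $G$ varies.

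The problem was solved by Green, Tao and Ziegler for cyclic groups of prime order \cite{GTZ}, and by Tao and Ziegler for vector spaces over a fixed finite field \cite{TZ}. Candela and Szegedy \cite{CS} treated all finite abelian groups, as well as a different family of seminorms on nilpotent groups. For general groups, Gowers and Hatami \cite{GH} settled the case $k=2$, even for matrix-valued functions. Jamneshan and Thom \cite{JT} proposed an inverse theory for higher $k$ on arbitrary groups. They classified quadratic maps, treated functions of norm close to $1$ on perfect groups of bounded commutator width, and asked what happens for small $\delta$. Alekseev and Thom \cite{AT} then found that the classification of polynomial maps becomes very complicated in the next degree: the universal group for cubic maps from $C_3$ contains a non-abelian free group. See also \cite{Moravec}.

\medskip

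Here we show that, for scalar functions or matrices of a fixed size, no such classification is needed. We obtain an inverse theorem for all finite groups, all $k$ and all $\delta$; we are not aware of an earlier one for any $k\geq3$. We write $\gamma_1(H)=H$ and $\gamma_{j+1}(H)=[\gamma_j(H),H]$. For a normal subgroup $N$, the function $E_Nf$ is the average of $f$ over the cosets of $N$. We set
\[
c(k):=k\,6^k\qquad\text{and}\qquad s(k):=(k-1)\,c(k).
\]

Our main result says that non-uniformity always comes from a virtually nilpotent quotient.

\begin{theorem}\label{main}
For all $k\geq1$ and $\varepsilon>0$ there is an $M$ with the following property. For every finite group $G$ and every $1$-bounded $f\colon G\to\C$, there is a normal subgroup $H$ of index at most $M$ such that
\[
\|f-E_Nf\|_{U^k}\leq\varepsilon,\qquad\text{where } N=\gamma_{c(k)+1}(H).
\]
\end{theorem}

To state the inverse theorem we recall some notions from \cite{CS}. For a face $F$ of $\{0,1\}^n$ and $g\in H$, let $g^F\colon\{0,1\}^n\to H$ be equal to $g$ on $F$ and to $1$ elsewhere. The group $\HK^n(H)$ of \emph{Host--Kra cubes} is generated by the $g^F$ with $g\in\gamma_j(H)$ and $\operatorname{codim}F\leq j$, for $j\geq1$. A \emph{nilspace polynomial of degree $s$} on $H$ is a function $\Psi\circ\phi$. Here $\phi$ maps $H$ to an $s$-step compact nilspace $Y$ of finite rank and sends Host--Kra cubes to cubes of $Y$, and $\Psi\colon Y\to\C$ is Lipschitz. Such nilspaces include $s$-step nilmanifolds and finite nilpotent groups of class $s$. There are countably many of them, and we fix an enumeration and metrics. The \emph{complexity} is at most $M$ if $Y$ is among the first $M$ and $\Psi$ is $M$-Lipschitz.

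\begin{theorem}\label{thm:inverse}
For all $k\geq2$ and $\delta>0$ there is an $M$ with the following property. Let $G$ be a finite group and let $f\colon G\to\C$ be $1$-bounded with $\|f\|_{U^k}\geq\delta$. Then there are a normal subgroup $H$ of index at most $M$, an element $a\in G$, and a $1$-bounded nilspace polynomial $\psi$ on $H$, of degree $s(k)$ and complexity at most $M$, such that
\[
\bigl|\E_{x\in H}\,f(ax)\overline{\psi(x)}\bigr|\geq 1/M.
\]
Conversely, such a correlation with $\psi$ of degree $s\geq1$ gives a positive lower bound on $\|f\|_{U^{s+1}}$ depending only on $s$ and $M$.
\end{theorem}

For abelian groups the degree can be taken to be $k-1$. This fails in general: for $k\geq4$, neither $c(k)$ nor $s(k)$ can be replaced by a number smaller than $2k-4$, see Proposition~\ref{prop:example}.

The method also gives a purely group-theoretic result. The case $k=1$ follows from a theorem of P.~M.~Neumann \cite{Neumann}, and the case $k=2$, with the optimal class $4$, is due to Eberhard and Shumyatsky \cite{ES}. Shalev \cite{Shalev} treated groups with a bounded number of generators.

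\begin{theorem}\label{thm:prob}
For all $k\geq1$ and $\varepsilon>0$ there is an $M$ with the following property. If $[x_0,x_1,\dots,x_k]=1$ holds with probability at least $\varepsilon$ in a finite group $G$, then $G$ has a nilpotent normal subgroup of index at most $M$ and class at most $6^{k+1}$.
\end{theorem}

We will use a second formula for the norms. Let $x_{i,0},x_{i,1}$ for $1\leq i\leq k$ be independent uniform elements of $G$, put $x_\omega:=x_{1,\omega_1}\cdots x_{k,\omega_k}$, and let $\cj$ denote complex conjugation. Induction on $k$ gives
\begin{equation}\label{eq:box}
\|f\|_{U^k}^{2^k}=\E\prod_{\omega\in\{0,1\}^k}\cj^{|\omega|}f(x_\omega).
\end{equation}
Thus $\|f\|_{U^k}$ is the box norm of $f(x_1\cdots x_k)$. By the standard properties of box norms \cite[Appendix B]{GT}, it is a seminorm, invariant under left and right translations, and
\begin{equation}\label{eq:GCS}
\Bigl|\E\prod_{\omega}\cj^{|\omega|}f_\omega(x_\omega)\Bigr|\leq\prod_\omega\|f_\omega\|_{U^k}.
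\end{equation}
The operator $E_N$ is an orthogonal projection and an average of translations. It commutes with translations, and $E_NE_{N'}=E_{NN'}$. Commutators are left-normed, and we put $[L,{}_0H]:=L$ and $[L,{}_{e+1}H]:=[[L,{}_eH],H]$. A quantity is \emph{bounded} if it is bounded in terms of the numerical parameters of the statement at hand. Likewise, $X\gg1$ means that $X$ has a positive lower bound depending only on these parameters.

\medskip

The proof of Theorem~\ref{main} is by induction on $k$. The difficulty is that the induction provides a different subgroup $H_h$ for each derivative $\Delta_hf$, and the intersection of these subgroups can have unbounded index. Section~\ref{sec:uniform} replaces them by a single subgroup. This is used twice in Section~\ref{sec:reduction}, where Theorem~\ref{main} is proved. Section~\ref{sec:nilpotent} deals with nilpotent groups and proves Theorem~\ref{thm:inverse}. Section~\ref{sec:applications} contains the lower bound on the degree, the answer to the scalar case of a question from \cite{JT}, and the proof of Theorem~\ref{thm:prob}.

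\section{Families of subgroups of bounded index}
\label{sec:uniform}

In this section $u,u',v,v'$ are independent uniform elements of the finite group $G$, and
\[
h_0:=uv^{-1},\qquad h_1:=u'v^{-1},\qquad h_2:=uv'^{-1},\qquad h_3:=u'v'^{-1}.
\]
Note that $h_0=h_2h_3^{-1}h_1$, and that $(h_0,h_i)$ is uniform in $G^2$ for $i=1,2,3$. The idea is to consider products of the subgroups $H_h$ in place of their intersection.

\begin{lemma}\label{lem:popular}
Let $M\geq1$ and $\lambda>0$. Let $(H_h)_{h\in G}$ be normal subgroups of index at most $M$. There is a normal subgroup $R$ of bounded index such that, with probability at least $1-\lambda$, we have $R\subseteq H_{h_0}H_{h_i}$ for $i=1,2,3$.
\end{lemma}

\begin{proof}
For a normal subgroup $K$, let $p(K)$ be the proportion of $h$ with $H_h\subseteq K$. Each $H_h$ lies in at most $2^M$ subgroups, so $\sum_Kp(K)\leq2^M$. Call $K$ popular if $p(K)\geq\lambda/(3\cdot2^M)$. There are at most $3\cdot4^M/\lambda$ popular subgroups, each of index at most $M$. Let $R$ be their intersection.

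Since $h_0$ and $h_i$ are independent, $H_{h_0}H_{h_i}$ equals a given $K$ with probability at most $p(K)^2$. Summing over the unpopular $K$, we see that $H_{h_0}H_{h_i}$ is unpopular with probability at most $\lambda/3$.
\end{proof}

\begin{lemma}\label{lem:fitting}
Let $e\geq0$, and let $H_0,\dots,H_3,R$ be normal subgroups of $G$ with $R\subseteq H_0H_i$ for $i=1,2,3$.
\begin{enumerate}
\item If $L\lhd G$ and $L_i:=[L,{}_eH_i]$, then $[L,{}_{6e}R]\subseteq L_0(L_1\cap L_2\cap L_3)$.
\item If $Y_i\lhd G$ and $[Y_i,{}_eH_i]=1$ for $0\leq i\leq 3$, then $[Y_0\cap Y_1Y_2Y_3,{}_{6e}R]=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start as in the proof of Fitting's theorem. Normal subgroups satisfy $[X,YZ]=[X,Y][X,Z]$ and $[X,Y]\subseteq X$. For $Y\lhd G$, the group $[Y,{}_{2e}H_0H_i]$ is therefore a product of iterated commutators, in each of which $H_0$ or $H_i$ occurs at least $e$ times. Hence
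\begin{equation}\label{eq:fitting}
[Y,{}_{2e}R]\subseteq[Y,{}_eH_0]\,[Y,{}_eH_i].
\end{equation}
For $Y\subseteq L$ this gives $[L_0Y,{}_{2e}R]\subseteq L_0(Y\cap L_i)$. Starting with $Y=L$ and taking $i=1,2,3$ in turn proves (1). For $W\lhd G$, \eqref{eq:fitting} gives $[Y_0\cap Y_iW,{}_{2e}R]\subseteq Y_0\cap W$. Three applications prove (2).
\end{proof}

We combine these lemmas with the quadruple argument of Gowers \cite{Gowers}. The outcome is similar in spirit to the concatenation theorems of Tao and Ziegler \cite{TZconc}.

\begin{prop}\label{prop:uniform}
Let $M\geq1$, $e\geq0$ and $\eta>0$. Let $L\lhd G$, let $(f_u)_{u\in G}$ be $1$-bounded functions on $L$, and let $(H_h)_{h\in G}$ be normal subgroups of $G$ of index at most $M$. Put $L_h:=[L,{}_eH_h]$ and assume that
\[
\E_{u,v}\bigl\|E_{L_{uv^{-1}}}(f_u\overline{f_v})\bigr\|_2^2\geq\eta.
\]
Then there is a normal subgroup $R$ of $G$ of bounded index such that $L':=[L,{}_{6e}R]$ satisfies
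\[
\E_{u,v}\bigl\|E_{L'}(f_u\overline{f_v})\bigr\|_2^2\geq\eta^8/4.
\]
\end{prop}

\begin{proof}
Put $\phi_{u,v}:=E_{L_{uv^{-1}}}(f_u\overline{f_v})$, a $1$-bounded function. The assumption reads
\[
\E_{t\in L}\,\E_{u,v}\,\phi_{u,v}(t)\overline{f_u(t)}f_v(t)\geq\eta.
\]
For fixed $t$ we remove $f_u$ and $f_v$ by two applications of the Cauchy--Schwarz inequality. H\"older's inequality in $t$ then gives
\begin{equation}\label{eq:cycle}
\E_{u,u',v,v'}\,\bigl\langle\phi_{u,v},\ \phi_{u',v}\,\phi_{u,v'}\,\overline{\phi_{u',v'}}\bigr\rangle\geq\eta^4.
\end{equation}
The second argument of this inner product is $1$-bounded and invariant under $Y:=L_{h_1}\cap L_{h_2}\cap L_{h_3}$. So the inner product has modulus at most
\[
\|E_Y\phi_{u,v}\|_2=\|E_{L_{h_0}Y}(f_u\overline{f_v})\|_2\leq 1.
\]
Choose $R$ by Lemma~\ref{lem:popular} with $\lambda=\eta^4/2$. By Lemma~\ref{lem:fitting}(1), we have $L'\subseteq L_{h_0}Y$ with probability at least $1-\lambda$, and in that case the last norm is at most $\|E_{L'}(f_u\overline{f_v})\|_2$. Thus \eqref{eq:cycle} gives $\E_{u,v}\|E_{L'}(f_u\overline{f_v})\|_2\geq\eta^4/2$, and the claim follows by Cauchy--Schwarz.
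\end{proof}

\section{Reduction to virtually nilpotent quotients}
\label{sec:reduction}

Proposition~\ref{prop:uniform} will show that a non-uniform function has a large component transforming by a representation of bounded dimension under a normal subgroup $L$. We first study how $G$ acts on such representations.

\subsection{Representations of normal subgroups}

Let $L\lhd G$. For a function or a representation $\theta$ on $L$ and $u\in G$, we put $\theta^u(t):=\theta(utu^{-1})$, so that $\theta^{uv}=(\theta^u)^v$. We need Jordan's theorem: a finite subgroup of ${\rm GL}_n(\C)$ has an abelian subgroup of index bounded in terms of $n$.

\begin{lemma}\label{lem:jordan}
Let $d,m\geq1$. Let $\sigma$ be an irreducible representation of $L$ of dimension at most $d$, and assume that $S:=\{g\in G\mid\sigma^g\cong\sigma\}$ has index at most $m$. Then $[L,{}_3H]\subseteq\ker\sigma$ for a normal subgroup $H$ of $G$ of bounded index.
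\end{lemma}

\begin{proof}
Let $V$ be the space of $\sigma$. Since $\sigma(L)$ spans ${\rm End}(V)$, each $g\in S$ determines a unique algebra automorphism $\alpha_g$ of ${\rm End}(V)$ with $\alpha_g(\sigma(t))=\sigma(gtg^{-1})$. This is a representation of $S$ of dimension at most $d^2$. By Jordan's theorem, a subgroup of bounded index in $S$ has abelian image. Let $H$ be its normal core in $G$.

Let $y\in[L,{}_2H]\subseteq L\cap[H,H]$. Then $\alpha_y$ is trivial. It is also conjugation by $\sigma(y)$, so $\sigma(y)$ is a scalar. Hence $\sigma(hyh^{-1})=\alpha_h(\sigma(y))=\sigma(y)$ for all $h\in H$, as required.
\end{proof}

For $\theta\colon L\to\C$ we define, with $x_\omega\in G$ as in \eqref{eq:box},
\[
\beta_0(\theta):=\E_{t\in L}\theta(t),\qquad
\beta_j(\theta):=\E_{t\in L}\,\E\prod_{\omega\in\{0,1\}^j}\cj^{|\omega|}\theta^{x_\omega}(t).
\]
For $j\geq1$, this is the average over $t$ of $\|x\mapsto\theta(xtx^{-1})\|_{U^j}^{2^j}$, so $\beta_j^{1/2^j}$ is a seminorm. We have $\beta_j(\theta^v)=\beta_j(\theta)$ and $\theta^u\overline{\theta^v}=(\theta^{uv^{-1}}\overline\theta)^v$. Separating the variables $x_{1,0},x_{1,1}$ therefore gives
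\begin{equation}\label{eq:beta}
\beta_{j+1}(\theta)=\E_h\,\beta_j(\theta^h\overline\theta).
\end{equation}
If $\theta$ is the character of a representation $\rho$, then $\beta_j(\theta)$ is the expected dimension of the space of $L$-fixed vectors in $\bigotimes_\omega\cj^{|\omega|}\rho^{x_\omega}$. Put $e_0:=0$ and $e_{j+1}:=6e_j+3$.

\begin{prop}\label{prop:rep}
Let $j\geq0$, $d\geq1$ and $\eta>0$. Let $\rho$ be a representation of $L$ of dimension at most $d$ whose character $\theta$ satisfies $\beta_j(\theta)\geq\eta$. Then there is a normal subgroup $H$ of $G$ of bounded index such that $[L,{}_{e_j}H]$ fixes a non-zero vector of $\rho$.
\end{prop}

\begin{proof}
For $j=0$ the assumption says that $L$ fixes a non-zero vector. Assume the result for $j$ and let $\beta_{j+1}(\theta)\geq\eta$. By the triangle inequality we may pass to a constituent, so that $\rho$ is irreducible and $\beta_{j+1}(\theta)\gg1$.

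By \eqref{eq:beta}, we have $\beta_j(\theta^h\overline\theta)\gg1$ for a proportion $\gg1$ of all $h$. For these $h$, the induction hypothesis gives $H_h\lhd G$ of bounded index such that $L_h:=[L,{}_{e_j}H_h]$ fixes a non-zero vector of $\rho^h\otimes\overline\rho$. The function $E_{L_h}(\theta^h\overline\theta)$ is the character of $L$ on the space of these fixed vectors, so its $L^2$-norm is at least $1$. For the other $h$ we put $H_h:=G$.

We apply Proposition~\ref{prop:uniform} to $f_u:=\theta^u/d$. It gives $R\lhd G$ of bounded index such that $L':=[L,{}_{6e_j}R]$ satisfies $E_{L'}(\theta^h\overline\theta)\neq0$ for a proportion $\gg1$ of all $h$. For these $h$, the restrictions of $\rho^h$ and $\rho$ to $L'$ share an irreducible constituent. Since $\rho|_{L'}$ has at most $d$ constituents, there are constituents $\sigma,\sigma'$ with $\sigma^h\cong\sigma'$ for a proportion $\gg1$ of all $h$. These $h$ form a coset of the stabilizer of $\sigma$, which thus has bounded index. Lemma~\ref{lem:jordan} gives $H'$ with $[L',{}_3H']\subseteq\ker\sigma$, and $H:=R\cap H'$ has the required property.
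\end{proof}

\subsection{The induction on the order}

We record the usual energy increment argument.

\begin{lemma}\label{lem:energy}
Let $\mathcal F$ be a convex, symmetric, translation-invariant set of $1$-bounded functions on $G$, let $\|\cdot\|$ be a seminorm, and fix $c,M,\varepsilon$. Assume that for each $g\in\mathcal F$ with $\|g\|\geq\varepsilon/2$ there is $H\lhd G$ of index at most $M$ with $\|E_{[G,{}_cH]}\,g\|_2\geq1/M$. Then for each $f\in\mathcal F$ there is $H\lhd G$ of index at most $M^{M^2}$ with $\|f-E_{[G,{}_cH]}f\|\leq\varepsilon$.
\end{lemma}

\begin{proof}
Start with $H=G$ and write $N=[G,{}_cH]$. If the conclusion fails for $H$, apply the assumption to $g:=(f-E_Nf)/2\in\mathcal F$ to obtain $H'$. With $N':=[G,{}_c(H\cap H')]$ we have
\[
\|E_{N'}f\|_2^2=\|E_Nf\|_2^2+4\|E_{N'}g\|_2^2\geq\|E_Nf\|_2^2+4/M^2.
\]
Replace $H$ by $H\cap H'$. This can happen at most $M^2$ times.
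\end{proof}

Put $c_1:=0$ and $c_{k+1}:=6c_k+e_k$. Since $e_k\leq6^k$, we have $c_k\leq c(k)$.

\begin{prop}\label{prop:weak}
Let $k\geq1$ and $\delta>0$. If $f$ is $1$-bounded and $\|f\|_{U^k}\geq\delta$, then $\|E_{[G,{}_{c_k}H]}f\|_2\gg1$ for a normal subgroup $H$ of bounded index.
\end{prop}

\begin{proof}
For $k=1$ we have $\|f\|_{U^1}=\|E_Gf\|_2$. Assume the result for $k$. Let $\mathcal D$ be the set of $1$-bounded functions $D$ such that $|\langle g,D\rangle|\leq\|g\|_{U^{k+1}}$ for all $g$. The main work is to prove the following claim.

\smallskip
\emph{Let $\varepsilon>0$. If $D\in\mathcal D$ and $\|D\|_2\geq\varepsilon$, then $\|E_{[G,{}_{c_{k+1}}H]}D\|_2\gg1$ for a normal subgroup $H$ of bounded index.}
\smallskip

\emph{Step 1: one subgroup for all derivatives.} We have $\|D\|_{U^{k+1}}\geq\|D\|_2^2\geq\varepsilon^2$. By \eqref{eq:gowers} and the induction hypothesis, there are normal subgroups $H_h$ of bounded index with
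\[
\E_h\|E_{[G,{}_{c_k}H_h]}\Delta_hD\|_2^2\gg1.
\]
Put $f_u(x):=D(ux)$. Then $f_u\overline{f_v}$ is a translate of $\Delta_{uv^{-1}}D$. Proposition~\ref{prop:uniform}, applied to functions on the whole of $G$, gives $R\lhd G$ of bounded index such that $L:=[G,{}_{6c_k}R]$ satisfies $\E_{u,v}\|E_L(f_u\overline{f_v})\|_2^2\gg1$. Let $\pi$ be the right regular representation, $(\pi(t)D)(y)=D(yt)$. Expanding the square, we get
\begin{equation}\label{eq:coefficient}
\E_{t\in L}|\langle D,\pi(t)D\rangle|^2
=\E_{t\in L}\,\E_{u,v,x}\,D(ux)\overline{D(uxt)}\,\overline{D(vx)}D(vxt)\gg1.
\end{equation}

\emph{Step 2: a large isotypic component.} Write $D=\sum_\rho D_\rho$ according to the isotypic decomposition of $\pi|_L$. Then $\langle\pi(t)D_\rho,D_\rho\rangle={\rm tr}(\rho(t)S_\rho)$, where $S_\rho$ is positive semidefinite of trace $\|D_\rho\|_2^2$. By Schur orthogonality, the left side of \eqref{eq:coefficient} is
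\[
\sum_\rho\frac{{\rm tr}(S_\rho^2)}{\dim\rho}\leq\sum_\rho\frac{\|D_\rho\|_2^4}{\dim\rho}\leq\max_\rho\frac{\|D_\rho\|_2^2}{\dim\rho}.
\]
So there is an irreducible $\rho$ of bounded dimension $d$ with $\|D_\rho\|_2\gg1$. Let $\theta$ be its character. The formula $D_\rho=d\,\E_{t\in L}\overline{\theta(t)}\pi(t)D$ shows that $|D_\rho|\leq d^2$. As $D\in\mathcal D$, we also have
\[
\|D_\rho\|_{U^{k+1}}\geq\langle D_\rho,D\rangle=\|D_\rho\|_2^2\gg1.
\]

\emph{Step 3: the action of $G$ on $\rho$.} By \eqref{eq:box},
\[
\|D_\rho\|_{U^{k+1}}^{2^{k+1}}=\E\,\Bigl|\E_y\prod_{\omega\in\{0,1\}^k}\cj^{|\omega|}D_\rho(yx_\omega)\Bigr|^2.
\]
The function $\pi(x)D_\rho$ is isotypic of type $\rho^{x^{-1}}$, and integration over $y$ is $\pi(L)$-invariant. Hence the inner average vanishes unless $\bigotimes_\omega\cj^{|\omega|}\rho^{x_\omega^{-1}}$ has a non-zero $L$-fixed vector. Since the inner average is bounded, such a vector exists with probability $\gg1$. The family $(x_\omega^{-1})$ is distributed like $(x_\omega)$, up to reversing the order of the coordinates of $\omega$. Thus $\beta_k(\theta)\gg1$.

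By Proposition~\ref{prop:rep}, there is $H'\lhd G$ of bounded index such that $[L,{}_{e_k}H']$ fixes a non-zero vector of $\rho$. This subgroup is normal in $L$ and $\rho$ is irreducible, so it lies in $\ker\rho$ and fixes $D_\rho$. It contains $N:=[G,{}_{c_{k+1}}(R\cap H')]$. Therefore $\langle E_ND,D_\rho\rangle=\|D_\rho\|_2^2$ and $\|E_ND\|_2\geq\|D_\rho\|_2\gg1$. This proves the claim.

\smallskip
Now let $f$ be $1$-bounded with $\|f\|_{U^{k+1}}\geq\delta$, and consider its dual function
\[
D(y):=\E\Bigl(\prod_{\omega\in\{0,1\}^{k+1}\setminus\{0\}}\cj^{|\omega|+1}f(x_\omega)\ \Big|\ x_{(0,\dots,0)}=y\Bigr).
\]
Then $D\in\mathcal D$ by \eqref{eq:GCS}, and $\langle f,D\rangle\geq\delta^{2^{k+1}}$. By the claim, Lemma~\ref{lem:energy} applies to $\mathcal D$ with the $L^2$-norm. It gives $H$ of bounded index such that $N:=[G,{}_{c_{k+1}}H]$ satisfies $\|D-E_ND\|_2\leq\delta^{2^{k+1}}/2$. Hence $\|E_Nf\|_2\geq|\langle f,E_ND\rangle|\geq\delta^{2^{k+1}}/2$.
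\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition~\ref{prop:weak}, Lemma~\ref{lem:energy} applies to the set of all $1$-bounded functions with the $U^k$-norm. We obtain $H$ of bounded index with $\|f-E_{N'}f\|_{U^k}\leq\varepsilon/2$ for $N':=[G,{}_{c_k}H]$. Since $N=\gamma_{c(k)+1}(H)$ lies in $N'$, we have $f-E_Nf=(1-E_N)(f-E_{N'}f)$. As $E_N$ does not increase the $U^k$-norm, the theorem follows.
\end{proof}

\section{Nilpotent groups and nilspace polynomials}
\label{sec:nilpotent}

Let $P$ be a finite nilpotent group. With its Host--Kra cubes it is a coset nilspace of finite rank, and it carries the seminorms
\[
\|f\|_{\HK^n}^{2^n}:=\E_{q\in\HK^n(P)}\prod_{\omega}\cj^{|\omega|}f(q(\omega)).
\]
We use the following case of the inverse theorem of Candela and Szegedy \cite[Theorem 1.6]{CS}: \emph{for all $s\geq1$ and $\eta>0$ there is an $m$, independent of $P$, such that every $1$-bounded $f$ with $\|f\|_{\HK^{s+1}}\geq\eta$ satisfies $|\langle f,\psi\rangle|\geq\eta^{2^{s+1}}/2$ for a $1$-bounded nilspace polynomial $\psi$ of degree $s$ and complexity at most $m$.}

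If $P$ is not abelian, the configurations $(x_\omega)$ in \eqref{eq:box} may form only a tiny part of $\HK^k(P)$. So we have to compare the two families of seminorms.

Call a function on $G^K$ an \emph{$r$-cylinder} if it is a product of $1$-bounded functions, each depending on at most $r$ of the variables. Let $\mathcal A_{r,K}$ be the set of $\phi\colon G\to\C$ for which $\phi(x_1\cdots x_K)$ is a convex combination of $r$-cylinders. This set consists of $1$-bounded functions and is closed under left translation and complex conjugation. It is contained in $\mathcal A_{r,j}$ for $1\leq j\leq K$, as one sees by setting variables equal to $1$. The operator in the next proof resembles those of \cite{CGS}.

\begin{lemma}\label{lem:cylinder}
Let $k,K\geq1$ and $\delta>0$. If $f$ is a $1$-bounded function on a finite group $G$ with $\|f\|_{U^k}\geq\delta$, then $\langle f,\phi\rangle\gg1$ for some $\phi\in\mathcal A_{k-1,K}$.
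\end{lemma}

\begin{proof}
For $k=1$ we take a constant. Assume the result for $k$ and let $\|f\|_{U^{k+1}}\geq\delta$. Then there are $\phi_h\in\mathcal A_{k-1,K}$ with $\eta:=\E_h\langle\Delta_hf,\phi_h\rangle\gg1$. Define
\[
(Tg)(x):=\E_h\,\phi_h(h^{-1}x)\,g(h^{-1}x).
\]
Then $\langle f,Tf\rangle=\eta$, so $\langle f,TT^*f\rangle\geq\eta^2$. The spectral measure of $f$ for the positive operator $TT^*$ has mass at most $1$. By H\"older's inequality, $\phi:=(TT^*)^Kf$ satisfies $\langle f,\phi\rangle\geq\eta^{2K}$.

It remains to show that $\phi\in\mathcal A_{k,K}$. Both $T$ and $T^*$ have the form $(Sg)(x)=\E_h\psi_h(x)g(hx)$ with $\psi_h\in\mathcal A_{k-1,K}$. Such operators preserve $\mathcal A_{k,1}$, which is the set of all $1$-bounded functions. So it suffices to check that $S$ maps $\mathcal A_{k,j}$ into $\mathcal A_{k,j+1}$ for $1\leq j<K$. For $g\in\mathcal A_{k,j}$ we have
\[
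(Sg)(x_1\cdots x_{j+1})=\E_h\,\psi_{hx_1^{-1}}(x_1x_2\cdots x_{j+1})\,g(hx_2\cdots x_{j+1}).
\]
Fix $h$. The second factor is a convex combination of $k$-cylinders. For each value of $x_1$, the first factor is the expectation of a random $(k-1)$-cylinder in the other variables. Choosing these cylinders independently for the different values of $x_1$, we write the first factor as the expectation of a random $k$-cylinder. Products of $k$-cylinders are $k$-cylinders, so $Sg\in\mathcal A_{k,j+1}$.
\end{proof}

\begin{lemma}\label{lem:HK}
Let $c,r\geq1$ and $n:=cr+1$. If $P$ has class at most $c$ and $\phi\in\mathcal A_{r,2^n}$, then $|\langle f,\phi\rangle|\leq\|f\|_{\HK^n}$ for all $f\colon P\to\C$.
\end{lemma}

\begin{proof}
Let $\alpha$ run through the subsets of $\{1,\dots,n\}$ with $1\leq|\alpha|\leq c$, in order of increasing size. Let $g_\alpha\in\gamma_{|\alpha|}(P)$ be independent and uniform. Then $\prod_\alpha g_\alpha$ is uniform in $P$, and $\phi(\prod_\alpha g_\alpha)$ is a convex combination of $r$-cylinders in the $g_\alpha$. Any $r$ of the sets $\alpha$ miss a common index, because $cr<n$. So it suffices to bound
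\[
I:=\E\,f\Bigl(\prod_\alpha g_\alpha\Bigr)\prod_{i=1}^nB_i,
\]
where $B_i$ is $1$-bounded and does not depend on the $g_\alpha$ with $i\in\alpha$. We apply the Cauchy--Schwarz inequality for $i=1,\dots,n$ in turn. The $i$-th application doubles all copies of the variables $g_\alpha$ with $i\in\alpha$ and removes all copies of $B_i$. We obtain
\[
|I|^{2^n}\leq\E\prod_{\omega\in\{0,1\}^n}\cj^{|\omega|}f(q(\omega)),\qquad q:=\prod_\alpha q_\alpha.
\]
Here the $q_\alpha$ are independent, and $q_\alpha$ is uniform in the group $K_\alpha$ of maps $\{0,1\}^n\to\gamma_{|\alpha|}(P)$ that depend only on the coordinates in $\alpha$.

We check that $q$ is uniform in $\HK^n(P)$. Let $Q_j$ be generated by the $g^F$ with $g\in\gamma_i(P)$, $\operatorname{codim}F\leq i$ and $i\geq j$. Then $Q_1=\HK^n(P)$ and $Q_{c+1}=1$. Since $[g^F,g'^{F'}]=[g,g']^{F\cap F'}$, the $Q_j$ are normal in $Q_1$ and $Q_j/Q_{j+1}$ is abelian. This quotient is generated by the subgroups $K_\alpha$ with $|\alpha|=j$, so $\prod_{|\alpha|=j}q_\alpha$ is uniform in it. By descending induction, $\prod_{|\alpha|\geq j}q_\alpha$ is uniform in $Q_j$.
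\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Apply Theorem~\ref{main} with $\varepsilon=\delta/2$ and put $g:=E_Nf$. By the triangle inequality, $\|g1_{aH}\|_{U^k}\gg1$ for some coset $aH$. If a function $g_0$ is supported on $H$, then $\Delta_hg_0=0$ for $h\notin H$, so \eqref{eq:gowers} gives
\begin{equation}\label{eq:subgroup}
\|g_0\|_{U^k(G)}^{2^k}=[G:H]^{-k-1}\,\|g_0\|_{U^k(H)}^{2^k}.
\end{equation}
Hence $x\mapsto g(ax)$ has $U^k$-norm $\gg1$ on $H$. It descends, with the same norm, to the group $P:=H/N$ of class at most $c(k)$. By Lemmas~\ref{lem:cylinder} and~\ref{lem:HK}, its $\HK^{s(k)+1}$-seminorm is $\gg1$. The theorem of Candela and Szegedy gives a nilspace polynomial $\psi$ on $P$, of degree $s(k)$ and bounded complexity, that correlates with it. We lift $\psi$ to $H$. Being $N$-invariant, it has the same correlation with $f(ax)$ as with $g(ax)$.

For the converse, let $\psi=\Psi\circ\phi$ have degree $s$, with target nilspace $Y$, and put $n:=s+1\geq2$. The $n$-cubes of $Y$ form a compact space, and each is determined by its vertices $q(\omega)$ with $\omega\neq0$. By the Stone--Weierstrass theorem, $\Psi(q(0))$ is uniformly within $1/(2M)$ of a finite sum $\sum_i\lambda_i\prod_{\omega\neq0}\Psi_{i,\omega}(q(\omega))$ with $1$-bounded $\Psi_{i,\omega}$. We may take $\sum_i|\lambda_i|$ to be bounded, since $Y$ ranges over a finite set and $\Psi$ over a compact one. The configurations $(x_\omega)$ in $H$ are Host--Kra cubes, so \eqref{eq:GCS} gives $\|f(a\,\cdot)\|_{U^n(H)}\gg1$.

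Fixing the variables $x_{i,1}$ in \eqref{eq:box} suitably, we find $1$-bounded functions $b_i$ of the variables other than $x_i$ such that
\[
\Bigl|\E_{x_1,\dots,x_n\in H}\,f(ax_1\cdots x_n)\prod_{i=1}^nb_i\Bigr|\gg1.
\]
Extend each $b_i$ by zero to $G^{n-1}$. The corresponding average over $G^n$ is smaller by the factor $[G:H]^n$. By $n$ applications of Cauchy--Schwarz its modulus is at most $\|f\|_{U^n(G)}$.
\end{proof}

\begin{remark}
For $f\colon G\to M_n(\C)$, the norms of \cite{GH,JT} are defined by $\Delta_hf(x)=f(hx)f(x)^*$ and the normalized trace. Expanding the trace and using \eqref{eq:GCS} gives $\|f\|_{U^k}\leq n\max_{i,j}\|f_{ij}\|_{U^k}$. So Theorem~\ref{main} holds for matrix-valued functions of operator norm at most $1$, with $M$ depending also on $n$. If such a function has large norm, Theorem~\ref{thm:inverse} applies to one of its entries.
\end{remark}

\section{An example and two applications}
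\label{sec:applications}

\subsection{A lower bound for the degree}

The following example is an analogue of the growth of the nilpotency class found in \cite{ES}.

\begin{prop}\label{prop:example}
Let $k\geq4$ and let $p>2k$ be a prime. For every $M$ there are a finite $p$-group $G$ and a $1$-bounded $f$ with $\|f\|_{U^k}\geq p^{-1/2}$, such that $E_{\gamma_{2k-4}(H)}f=0$ for all normal subgroups $H$ of index at most $M$.
\end{prop}

\begin{proof}
Let $V:=\F_p^{2n}$ with $n$ large, let $Q(v):=\sum_{i=1}^nv_iv_{n+i}$, and let $\chi$ be a non-trivial character of $\F_p$. Let $A$ be the additive group of functions
\[
a=\sum_{j=0}^{k-2}P_jQ^j\colon V\to\F_p,\qquad\deg P_j\leq k-2-j.
\]
It is translation-invariant, since translation changes $Q$ by an affine function. Let $G:=A\rtimes V$ with $(a,v)(a',v')=(a+a'(\cdot+v),v+v')$, and put $f(a,v):=\chi(a(0))$.

On the set $\{Q=0\}$, which has density at least $1/p$, we have $a=P_0$. Expanding the indicator function of this set gives $|\E\,\chi(a-P_0+tQ)|\geq1/p$ for some $t\in\F_p$. As $P_0-tQ$ has degree at most $k-2$, we get $\|\chi(a)\|_{U^{k-1}(V)}\geq1/p$ for all $a\in A$. For $x_i=(a_i,v_i)$, the function $f(x_1\cdots x_k)$ equals $\chi(a_k(v_1+\dots+v_{k-1}))$ times a unimodular function that does not depend on $x_k$. So \eqref{eq:box} gives
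\[
\|f\|_{U^k}^{2^k}=\E_{a,a'}\|\chi(a-a')\|_{U^{k-1}(V)}^{2^{k-1}}\geq p^{-2^{k-1}}.
\]

Now let $H$ have index at most $M$, and let $V'$ be its image in $V$. The linear forms $\ell$ with $\ell Q^{k-3}\in H$ form a subspace of index at most $M$, so their common kernel has at most $M$ elements. For large $n$, the form $Q$ does not vanish identically on $V'$, and so it is non-zero on at least half of $V'$. We can thus choose $v\in V'$ and such an $\ell$ with $\ell(v)Q(v)\neq0$. The $(2k-5)$-fold commutator of $\ell Q^{k-3}$ with a lift of $v$ is the non-zero constant $\pm(2k-5)!\,\ell(v)Q(v)^{k-3}$. Hence $\gamma_{2k-4}(H)$ contains the constants $\F_p\subseteq A$, and $f$ has average zero on each of their cosets.
\end{proof}

A nilspace polynomial of degree $s$ on $H$ is constant on the cosets of $\gamma_{s+1}(H)$. Indeed, multiplying one vertex of a constant $(s+1)$-cube by an element of $\gamma_{s+1}(H)$ gives a cube with the same remaining vertices. So both the class in Theorem~\ref{main} and the degree in Theorem~\ref{thm:inverse} have to be at least $2k-4$.

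\subsection{Collapse of the hierarchy}

Jamneshan and Thom \cite[Section 1]{JT} asked whether, for suitable classes of groups, the higher norms reduce to the $U^2$-norm even for small $\delta$. For scalar functions we can determine all such classes.

\begin{corollary}
Let $k\geq3$. For a class $\mathcal G$ of finite groups, the following are equivalent.
\begin{enumerate}
\item For every $\delta>0$ there is $\delta'>0$ such that $\|f\|_{U^k}\geq\delta$ implies $\|f\|_{U^2}\geq\delta'$, for all $1$-bounded functions on groups in $\mathcal G$.
\item For every $M$, the normal subgroups of index at most $M$ in groups from $\mathcal G$ have abelianizations of uniformly bounded order.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (2) and apply Theorem~\ref{main} with $\varepsilon=\delta/2$. The order of a nilpotent group is bounded in terms of its class and the order of its abelianization, so $G/N$ has bounded order. On groups of bounded order the norms $U^k$ and $U^2$ are uniformly equivalent. Hence $\|f\|_{U^2}\geq\|E_Nf\|_{U^2}\gg1$.

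Conversely, every finite abelian group $B$ has a quadratic phase $g$ with $\|g\|_{U^2}^4=1/|B|$. On $\mathbb Z/m\mathbb Z$ take $e^{2\pi ix^2/m}$ for odd $m$ and $e^{\pi ix^2/m}$ for even $m$, and in general take products. For $B=H/[H,H]$, lift $g$ to $H$ and extend it by zero. As $\|g\|_{U^k(H)}=1$, formula \eqref{eq:subgroup} shows that (1) fails if (2) does.
\end{proof}

\subsection{Probabilistically nilpotent groups}

For $H\lhd G$, let $Z_e(H)$ be the largest normal subgroup $Y$ of $G$ with $[Y,{}_eH]=1$.

\begin{proof}[Proof of Theorem \ref{thm:prob}]
We begin with an observation. Let $y\colon G\to G$ be a map such that $y^{-1}(W)$ is a subgroup for every $W\lhd G$. Suppose that $y(h)\in Z_e(H_h)$ for all $h$ in a set $X$ of density $\eta\gg1$, where the $H_h$ are normal of bounded index. Then there is $R\lhd G$ of bounded index such that $y^{-1}(Z_{6e}(R))$ has bounded index.

Indeed, put $H_h:=G$ for $h\notin X$ and choose $R$ by Lemma~\ref{lem:popular} with $\lambda=\eta^4/2$. By Cauchy--Schwarz, all of $h_0,\dots,h_3$ lie in $X$ with probability at least $\eta^4$. In that case $h_0=h_2h_3^{-1}h_1$ gives $y(h_0)\in Y_0\cap Y_1Y_2Y_3$ for $Y_i:=Z_e(H_{h_i})$. By Lemma~\ref{lem:fitting}(2), we have $y(h_0)\in Z_{6e}(R)$ with probability at least $\eta^4/2$.

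Put $n_0:=0$ and $n_{j+1}:=6n_j+1$. We show by induction that if $a\in G$ satisfies $[a,x_1,\dots,x_j]=1$ with probability $\gg1$, then $a\in Z_{n_j}(H)$ for some $H\lhd G$ of bounded index. For $j=0$ we have $a=1$. To pass from $j$ to $j+1$, apply the induction hypothesis and the observation to $y(h):=[a,h]$. Then the centralizer of $a$ modulo $Z_{6n_j}(R)$ has bounded index. Its normal core $H'$ centralizes all conjugates of $a$ modulo $Z_{6n_j}(R)$, so $a\in Z_{n_{j+1}}(R\cap H')$.

By assumption, this applies with $j=k$ to a proportion $\gg1$ of all $a$. The observation for $y(h):=h$ now gives $R$ of bounded index such that $Z_{6n_k}(R)$ has bounded index. The normal subgroup $R\cap Z_{6n_k}(R)$ is nilpotent of class at most $6n_k\leq6^{k+1}$.
\end{proof}

\subsection{Final discussion}

The proofs of Theorems~\ref{main} and~\ref{thm:prob} give explicit, though large, bounds for $M$. The complexity bound in Theorem~\ref{thm:inverse} is inherited from \cite{CS}. For $k\geq4$ the least possible class in Theorem~\ref{main} lies between $2k-4$ and $k\,6^k$, and we do not know whether it grows linearly.

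Our constants depend on the size of the matrices, and for Theorem~\ref{main} they must: a non-trivial irreducible unitary representation of a large non-abelian simple group has $U^2$-norm $1$ and mean zero. We have not proved an inverse theorem that is uniform in the dimension. Such a theorem would have to account for all finite-dimensional unitary representations of the universal groups studied in \cite{JT,AT}.

\end{document}
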